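\documentclass[oneside]{amsart}
\usepackage{cite,amssymb,mathtools,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\AL}{\mathcal{A}}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\begin{document}

\title[Biased random walk on the incipient infinite cluster]{Functional limit theorems for biased random walk on the incipient infinite cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the random walk with a fixed non-zero bias on the incipient infinite cluster of critical percolation, on the triangular lattice and in high dimensions. We show that $X_n/\log n$ converges in distribution to a non-zero limit, and prove a functional limit theorem on exponential time scales. The limit is a pure-jump process that is a deterministic function of the scaling limit of the cluster. As a consequence the walk ages and localises; in the plane, it is found within a bounded distance of a single site. The main step in the plane is to show that the loops of the cluster never offer the walk a macroscopic choice of trap.
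\end{abstract}
\maketitle

\section{Introduction}

Trap models with slowly varying traps serve as caricatures of random walks that move logarithmically slowly. Croydon and Muirhead \cite{CM} found the scaling limit of the simplest such model, the Bouchaud trap model (BTM) on the integers, taking biased random walk on a critical tree as a motivating example. That example is in turn a substitute for a problem from physics: the motion of a particle on a critical percolation cluster in a constant external field \cite{BD,HBA}. Above criticality, the walk has positive speed for weak fields and polynomially slow motion for strong ones (see \cite{BGP,Sz,FH} and the survey \cite{BAF}). At criticality there are obstacles on every scale, and the time needed to overcome one is exponential in its size.

Barma and Dhar \cite{BD} distinguished two kinds of obstacle: dead ends, and stretches of the backbone that run against the field. Each has been analysed in a model from which the other is absent. Dead ends were treated on critical Galton-Watson trees by Croydon, Fribergh and Kumagai \cite{CFK}, and the backbone was modelled as the range of a random walk by Croydon \cite{Cr13}. Andriopoulos \cite{An} considered spatially embedded critical trees, with a bias that vanishes as the tree grows. For the critical percolation cluster itself the problem is recorded as open in \cite[Section 2.3]{Cr20}, and we know of no later rigorous result for a fixed bias. Here we obtain the scaling limit of this walk, both in the plane and in high dimensions.

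We work with one of the following two models.
\begin{itemize}
\item \emph{The plane}: critical site percolation on the triangular lattice ($d=2$).
\item \emph{High dimensions}: critical bond percolation on $\mathbb{Z}^d$, either nearest-neighbour with $d$ sufficiently large, or sufficiently spread-out with $d>6$.
\end{itemize}
Let $\PP$ be the incipient infinite cluster (IIC) measure of \cite{Ke,HJ}, and $\CC$ the cluster of the origin. Fix $\ell\in\RR^d\setminus\{0\}$ and give each edge $\{x,y\}$ of $\CC$ the conductance
\[ c(x,y):=e^{\ell\cdot(x+y)/2}. \]
The \emph{biased random walk} $X=(X_n)_{n\ge0}$ steps from $x$ to $y$ with probability $c(x,y)/\pi(x)$, where $\pi(x):=\sum_y c(x,y)$. We write $P^\CC_x$ for its quenched law when started from $x$, and $\mathbb{P}:=\int P_0^\CC(\cdot)\,d\PP$ for its annealed law.

\subsection{The scaling limit}
Let $\CC_r$ denote the cluster $\CC$, rooted at $0$, with the position map $\varphi_r(x):=x/r$ and the following metric $d_r$. In the plane, $d_r(x,y)$ is $r^{-1}$ times the least Euclidean diameter of an open path from $x$ to $y$. In high dimensions it is a constant multiple of $r^{-2}$ times the graph distance. As $r\to\infty$, $\CC_r$ converges to an unbounded space $(F,d_F)$ with a root $o$ and a continuous map $\varphi:F\to\RR^d$ (Proposition~\ref{prop:conv}). In the plane, $F$ is a $\mathrm{CLE}_6$ gasket blown up around a typical point. In high dimensions it is Aldous' self-similar continuum random tree \cite{Al}, and $\varphi$ is a Brownian motion indexed by it.

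We call $V:=\ell\cdot\varphi$ the \emph{height}, so that the walk is pushed upwards. The best route between two points is described by
\[ w(x,y):=\sup\Big\{\min_\gamma V:\ \gamma\text{ is a path from $x$ to $y$}\Big\}. \]
The \emph{depth} of $y$ is the height that must be given up in order to reach a higher point,
\[ D(y):=\inf\{V(y)-w(y,x):\ V(x)>V(y)\}. \]
We say that $y$ is a \emph{trap} if $D(y)>0$, and a \emph{$t$-trap} if $D(y)>t$.

In time $e^{rt}$ the walk on $\CC_r$ can lose a height of $t$, but no more. This suggests that, once it has visited $x$, it will not fall below the \emph{floor}
\[ m_t(x):=\sup_y\,\min\{w(x,y),\,V(y)-t\}. \]
Accordingly, we call a path $\gamma$ \emph{$(t,\delta)$-greedy} if
\[ V(\gamma(v))\ge m_t(\gamma(u))-\delta\qquad\text{whenever }u\le v. \]
The same definitions apply on $\CC_r$, with $V:=\ell\cdot\varphi_r$. Our first result is that this constraint singles out one trap.

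\begin{theorem}[Construction of the limit process]\label{thm:Z}
For each $t>0$ there is almost-surely a point $Z_t\in\RR^d$ with the following property: for all small $\delta>0$ there exists a $(t,\delta)$-greedy path from $o$ to a $t$-trap, and every such path ends at position $Z_t$.

The process $(Z_t)_{t>0}$ has a version that is a right-continuous step function on each compact subset of $(0,\infty)$. The height $\ell\cdot Z_t$ is strictly positive and non-decreasing, and $(Z_{at})_{t>0}\stackrel{d}{=}(aZ_t)_{t>0}$ for all $a>0$.
\end{theorem}

We write $D_t$ for the depth of the selected trap.

\subsection{Main results}
The following theorems hold in both models and for every $\ell\neq0$.

\begin{theorem}[Functional limit theorem]\label{thm:flt}
Under $\mathbb{P}$, as $r\to\infty$,
\[ \left(\frac1r X_{\floor{e^{rt}}}\right)_{t>0}\Rightarrow (Z_t)_{t>0} \]
in the sense of finite-dimensional distributions and in $L_{1,\rm loc}([0,\infty))$, jointly with the convergence of $\CC_r$ to $F$. In particular,
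\[ \frac{X_n}{\log n}\Rightarrow Z_1,\qquad\text{where }\ell\cdot Z_1>0\text{ almost-surely.} \]
\end{theorem}

\begin{theorem}[Localisation]\label{thm:loc}
Let $\hat X_n$ be a most likely value of $X_n$ under $P_0^\CC$. Then $(X_n-\hat X_n)/\log n\to0$ in $\mathbb{P}$-probability. In the plane, $(X_n-\hat X_n)_{n\ge1}$ is tight under $\mathbb{P}$.
\end{theorem}

\begin{theorem}[Ageing]\label{thm:age}
Let $f(h)$ be the probability that $D_1>h$. Then $f$ is continuous on $[1,\infty)$, with $f(1)=1$ and $f(\infty)=0$, and for every $h>1$,
\[ \lim_{\varepsilon\to0}\limsup_{n\to\infty}\left|\mathbb{P}\left(|X_{\floor{n^h}}-X_n|\le\varepsilon\log n\right)-f(h)\right|=0. \]
In the plane this also holds with $\varepsilon\log n$ replaced by $1/\varepsilon$.
\end{theorem}

\begin{remark}
The strength of the bias enters the limit only as a scale factor: replacing $\ell$ by $a\ell$ replaces $Z$ by $Z/a$ in distribution. In contrast to the limit of the BTM in \cite{CM}, whose quenched law charges two sites, $Z$ retains none of the randomness of the walk. In this respect the model is closer to Sinai's walk \cite{Si}, and the planar part of Theorem~\ref{thm:loc} is an analogue of Golosov's theorem \cite{Go}.
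\end{remark}

\begin{remark}
The main difficulty is Theorem~\ref{thm:Z} in the plane. On a tree, routes to different $t$-traps can part only at a locally finite set of branch points. A planar cluster has loops on all scales, so that a microscopic decision of the walk might conceivably change its destination. To exclude this, we divide the cluster into basins by flooding it from above, as in the watershed algorithm of \cite{VS}. Colour symmetry and the non-planarity of $K_{3,3}$ show that there are only boundedly many places where two basins touch and which can be approached from below. We then show that, on a positive fraction of the scales around such a place, there is a positive chance that no approach is greedy.
\end{remark}

\begin{remark}
Two recent preprints supply the geometry of large finite clusters: \cite{DMMY} in the plane and \cite{BH} in high dimensions. We state what we need from them, and pass to the IIC, in the appendix. Our estimates for the walk are of the kind familiar from metastability \cite{FW} and from \cite{Si,Cr13}. We do not treat the intermediate dimensions, and we have no closed formula for $f$.
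\end{remark}

Section~\ref{sec:prelim} gathers facts about the clusters, electrical networks and planar arm events. In Section~\ref{sec:walk} we derive the theorems from three geometric conditions on $F$. These are verified in high dimensions in Section~\ref{sec:tree} and in the plane in Section~\ref{sec:plane}, which also contains the lattice-scale statements. Appendix~\ref{sec:app} proves the convergence of $\CC_r$.

\section{Preliminary results}\label{sec:prelim}

\subsection{The clusters and their traps}

\begin{proposition}[Convergence of the IIC]\label{prop:conv}
As $r\to\infty$, $\CC_r$ converges in distribution to $(F,d_F,o,\varphi)$ in the pointed Gromov-Hausdorff topology for spaces with a continuous map to $\RR^d$. The space $F$ is unbounded, its closed balls are compact, and any $x,y\in F$ are joined by a path of diameter at most $2d_F(x,y)$. For $a>0$, multiplying $\varphi$ by $a$ and $d_F$ by a suitable constant preserves its law.
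\end{proposition}

Given a sequence $r\to\infty$, we use the Skorohod representation to make this convergence almost sure. Points of $\CC_r$ and $F$ can then be assigned \emph{partners}, the roots being partners, so that distances and positions agree up to $o(1)$ uniformly on bounded sets. In both spaces nearby points are joined by small paths. Hence any path in a bounded part of one space is followed, within $o(1)$ and in the same order, by a path in the other. We refer to this as \emph{transferring} a path.

Put $K_a:=\{x\in F:w(o,x)\ge-a\}$, and define $K_a^r\subseteq\CC_r$ likewise. Our three conditions are as follows.
\begin{itemize}
\item[(H1)] $K_a$ is bounded for every $a$.
\item[(H2)] If $y,y'$ are traps of equal height, then $\varphi(y)=\varphi(y')$ and $w(y,y')=V(y)$.
\item[(H3)$_t$] For some $\delta>0$, all $t$-traps that can be reached from $o$ by a $(t,\delta)$-greedy path have the same height.
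\end{itemize}

\begin{lemma}[Local finiteness of traps]\label{lem:traps}
Assume {\rm(H1)} and {\rm(H2)}, and let $a,t>0$.
\begin{enumerate}[\rm(i)]
\item Traps of equal height have equal depth, and the $t$-traps in $K_a$ have finitely many heights.
\item The sets $K^r_a$ are uniformly bounded for large $r$, and so have $O(r^d)$ vertices. On them, $w$ and $m_t$ differ from their values at partners by $o(1)$, uniformly.
\end{enumerate}
If {\rm(H1)} and {\rm(H2)} hold almost-surely, then a fixed $t>0$ is almost-surely not the depth of a trap.
\end{lemma}
\begin{proof}
We have $w(x,z)\ge\min\{w(x,y),w(y,z)\}$. It follows that $w$ and $m_t$ are continuous, and that $K_a$ is compact. If $w(y,y')=V(y)=V(y')$, then $w(y,\cdot)=w(y',\cdot)$, so the depths agree. Two $t$-traps of different heights satisfy
\begin{equation}\label{eq:twotraps}
w(y,y')<\min\{V(y),V(y')\}-t,
\end{equation}
and so are uniformly separated in $K_a$. This proves (i).

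If the sets $K^r_a$ were not uniformly bounded, transferring initial segments of paths would contradict the boundedness of $K_{a+1}$. The paths relevant to $w$ and $m_t$ on $K_a$ lie in $K_{a+t+1}$, and similarly in $\CC_r$, so transferring them gives (ii).

Finally, the set of depths is countable by (i). By Fubini's theorem almost every $t$ is almost-surely not a depth, and scaling extends this to every $t$.
\end{proof}

\subsection{Random walks and resistance}
Let $\tau_A$ be the hitting time of $A$, and $R$ the effective resistance for the conductances $c$. Suppose that the component $U$ of $x$ in $\CC\setminus A$ is finite. We use the standard bounds (see \cite[Chapter 2]{LP})
\begin{gather}
P^\CC_x(\tau_A<\tau_y)\le\frac{R(x,y)}{R(x,A)},\qquad E^\CC_x\tau_A\le\sum_{z\in U}\pi(z)R(z,A),\label{eq:res}\\
P^\CC_y(X_n=z)\le\frac{\pi(z)}{\pi(y)}.\label{eq:rev}
\end{gather}
On $\CC_r$, both $\pi(x)$ and the conductances at $x$ are comparable to $e^{rV(x)}$.

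\subsection{Arm events in the plane}\label{subsec:arms}
For geometric statements in the plane we take $|\ell|=1$, use the lattice of mesh $1/r$, and choose coordinates in which $V$ is the vertical one. Balls $B(x,u)$ and annuli are taken in the supremum norm of these coordinates. We write $P$ for critical percolation, and use the RSW, FKG and BK inequalities and quasi-multiplicativity freely (see \cite{No}).

A \emph{half-annulus} is the upper or lower half of an annulus. It \emph{has three arms} if it is crossed by three disjoint paths that are alternately open and closed, in either pattern. It \emph{has four arms} if it has a further disjoint crossing of either type. For radii $1/r\le u<v$,
\begin{equation}\label{eq:arms}
P(\text{three arms})\le C(u/v)^2,\qquad P(\text{four arms})\le C(u/v)^{2+c}.
\end{equation}
The first bound is the universal half-plane exponent (see \cite{LSW,No}). Its proof rests on RSW and translation invariance, and does not depend on the direction of the half-plane. The second follows from Reimer's inequality \cite{Re}.

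Let $Q_\varepsilon:=P(\,\cdot\mid 0\leftrightarrow\partial B(0,\varepsilon))$. By quasi-multiplicativity, for events $E$ determined in $B(0,M)$ and $\varepsilon<M$,
\begin{equation}\label{eq:ac}
\PP(E)\le C\,Q_M(E)\le C(\varepsilon,M)\,Q_\varepsilon(E).
\end{equation}
The one-arm exponent is $5/48$ in the plane and $1/3$ in the half-plane \cite{LSW,SW}. The first inequality in \eqref{eq:ac} therefore gives, for fixed $u<v$, either sign, and large $r$,
\begin{equation}\label{eq:half}
\PP\big(B(0,u)\leftrightarrow\partial B(0,v)\text{ within }\{\pm V\ge-u\}\big)\le C(u/v)^c.
\end{equation}

\begin{lemma}[General position]\label{lem:gen}
Fix $M,v>0$. With $\PP$-probability tending to one as $r\to\infty$ and then $\delta\to0$, the following hold in $B(0,M)$.
\begin{enumerate}[\rm(a)]
\item No open path of diameter $v$ lies in a horizontal strip of height $\delta$.
\item No half-annulus of radii $\delta,v$ has four arms.
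\item If two half-annuli of radii $\delta,v$ have three arms, and the heights of their centres differ by at most $2\delta$, then their centres are within distance $3v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under $P$, we round centres to a grid of mesh $\delta$, enlarging the half-planes and adjusting the radii by constant factors. Union bounds then give failure probabilities $O(\delta^{-2}e^{-cv/\delta})$, $O(\delta^{-2}\delta^{2+c})$ and $O(\delta^{-3}\delta^4)$.

To pass to $\PP$ we use \eqref{eq:ac}. A path as in (a) has a subpath of diameter $v/4$ outside $B(0,v/8)$. In (b) and (c), centres in $B(0,2\varepsilon)$ can be ignored by \eqref{eq:half}, at a cost that vanishes with $\varepsilon$. For the other centres we stop the arms at distance $\varepsilon/2$.
\end{proof}

\section{The scaling limit of the walk}\label{sec:walk}

\subsection{Quenched estimates}
In this subsection we fix a realisation of the coupled spaces for which (H1) and (H2) hold. Constants may depend on it, and $r$ is large.

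\begin{lemma}[The walk is greedy]\label{lem:greedy}
Let $0<\delta<t$. With $P^\CC_0$-probability at least $1-e^{-r\delta/2}$, the path $(X_n)_{n\le e^{rt}}$ is $(t,\delta)$-greedy in $\CC_r$ and stays in $K^r_{2t}$.
\end{lemma}
\begin{proof}
Take $x\in K^r_{2t}$, put $m:=m_t(x)\ge V(x)-t$, and choose $y$ with $w(x,y)\ge m$ and $V(y)\ge m+t$. Let $A:=\{V<m-\delta\}$. The component $U$ of $x$ in $\CC_r\setminus A$ lies in $K^r_{4t}$, and so has $O(r^d)$ vertices. Hence
\[ R(x,y)\le Cr^de^{-rm},\qquad R(x,A)\ge cr^{-d}e^{-r(m-\delta)}. \]
By \eqref{eq:res}, $P_x^\CC(\tau_A<\tau_y)\le Cr^{2d}e^{-r\delta}$. Summing \eqref{eq:rev} over $n\le e^{rt}$ and over the outer boundary of $U$ gives $P_y^\CC(\tau_A\le e^{rt})\le Cr^de^{-r\delta}$.

Now apply these bounds at the first visit to each $x\in K^r_{2t}$, and take a union bound. The case $x=0$ shows that the walk stays in $K^r_{2t}$.
\end{proof}

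\begin{proposition}[Capture by a single trap]\label{prop:capture}
Suppose also that {\rm(H3)}$_t$ holds and that $t$ is not a depth. Then there is a point $Z_t$ with the property in the first sentence of Theorem~\ref{thm:Z}. Moreover, there are sets $U\subseteq\CC_r$, with highest vertex $b$, such that $\varphi_r(b)\to Z_t$, $m_t\le V(b)-t$ on $U$, and
\begin{equation}\label{eq:capture}
P^\CC_0\big(X_{\floor{e^{rt}}}\in S\big)\le e^{-cr}+\sum_{x\in S\cap U}\frac{\pi(x)}{\pi(b)}\qquad\text{for all }S\subseteq\CC_r.
\end{equation}
For each $\varepsilon>0$, the quenched probability that $|\varphi_r(X_{\floor{e^{rt}}})-Z_t|>\varepsilon$ is exponentially small in $r$.
\end{proposition}
\begin{proof}
Choose $t$-traps $y_1,\dots,y_k$ representing the heights of the $t$-traps in $K_{4t}$. Choose $\eta\in(0,t/4)$ such that no trap in $K_{4t}$ has depth in $[t-3\eta,t+3\eta]$. Let $U_i$ be the cluster of a partner of $y_i$ in $\{V\ge V(y_i)-t-\eta\}$, and let $b_i$ be its highest vertex, with ties broken in a fixed order. The definition of the floor gives $m_t\le V(b_i)-t$ on $U_i$.

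Any limit point $x$ of vertices of $U_i$ has $w(y_i,x)\ge V(y_i)-t-\eta$. Hence $V(x)\le V(y_i)$, and if equality holds then $x$ is a trap. By (H2), vertices $x_r\in U_i$ therefore satisfy
\begin{equation}\label{eq:top}
V(x_r)\to V(y_i)\quad\Longrightarrow\quad\varphi_r(x_r)\to\varphi(y_i)\ \text{ and }\ w(x_r,b_i)\to V(y_i).
\end{equation}
This applies in particular to $b_i$, and to the partners of any trap of height $V(y_i)$.

Let $x\in K^r_{2t}$, with partner $\bar x$, and let $y$ maximise $V$ on the compact set $\{w(\bar x,\cdot)\ge V(\bar x)-t+2\eta\}\subseteq K_{4t}$. Then $D(y)\ge t-2\eta$, so $y$ is a $t$-trap. By \eqref{eq:top}, $w(x,b_i)\ge V(x)-t+\eta$ for some $i$, and thus
\[ \pi(x)R(x,b_i)\le Cr^de^{r(t-\eta)}. \]
By \eqref{eq:res}, the expected time to hit $\{b_1,\dots,b_k\}$ or to leave $K^r_{2t}$ is at most $Cr^{2d}e^{r(t-\eta)}$. With Lemma~\ref{lem:greedy}, this shows that, up to an exponentially small probability, the walk reaches some $b_i$ before time $e^{rt}$ along a $(t,\delta)$-greedy path.

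Transferring such a path gives a $(t,2\delta)$-greedy path from $o$ to a $t$-trap of height $V(y_i)$. For small $\delta$, (H3)$_t$ leaves only one possible index $i$. Set $Z_t:=\varphi(y_i)$, $U:=U_i$ and $b:=b_i$. The first assertion follows from (H2) and (H3)$_t$.

Since $m_t(b)\ge V(b)-t$, a greedy walk with $\delta<\eta/2$ stays in $U$ after hitting $b$. The Markov property and \eqref{eq:rev} then give \eqref{eq:capture}. Finally, by \eqref{eq:top}, the vertices of $U$ at distance more than $\varepsilon$ from $Z_t$ have height at most $V(b)-c(\varepsilon)$.
\end{proof}

\subsection{Proofs of the main results}
Sections~\ref{sec:tree} and \ref{sec:plane} show that (H1), (H2) and, for each fixed $t$, (H3)$_t$ hold almost-surely, whatever the value of $\ell$. We assume this here. The two lattice-scale statements are left to Section~\ref{subsec:lattice}.

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
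Proposition~\ref{prop:capture} applies almost-surely for each $t$, and hence almost-surely for almost every $t$. Self-similarity is inherited from $F$.

Let $t<t'$ be two values to which the proposition applies. If $t'<D_t$, then the trap selected at time $t$ is a $t'$-trap. By Lemma~\ref{lem:greedy}, the walk reaches it along a $(t',\delta)$-greedy path, so $Z_{t'}=Z_t$.

In general, the floor $m_{t'}$ decreases by at most $\delta$ along a $(t',\delta)$-greedy path. It is at least $\ell\cdot Z_t-t'-o(1)$ at time $e^{rt}$, and at most $\ell\cdot Z_{t'}-t'+o(1)$ at time $e^{rt'}$. Thus $\ell\cdot Z_{t'}\ge\ell\cdot Z_t$. The inequality is strict if $t'>D_t$, because equal heights force equal depths. Lemma~\ref{lem:traps}(i) now provides the step function version.

The same comparison of floors, at times $0$ and $e^{rt}$, gives $\ell\cdot Z_t\ge m_t(o)+t$. The right-hand side is positive if $D(o)=0$. By scaling, $D(o)\in\{0,\infty\}$ almost-surely. If $D(o)=\infty$, then $V\le0$ on the unbounded space $F$, which contradicts (H1) for the bias $-\ell$.
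\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:flt}, \ref{thm:loc} and \ref{thm:age}]
In the coupling, $r^{-1}X_{\floor{e^{rt}}}\to Z_t$ in probability for every $t$. By Lemma~\ref{lem:greedy}, these variables are with high probability bounded uniformly in $t\le T$. Fubini's theorem then gives convergence in probability in $L_1([0,T])$. This proves Theorem~\ref{thm:flt}, whose last statement is the case $r=\log n$, $t=1$.

The vertex $\hat X_n$ has quenched probability at least $c(\log n)^{-d}$. The exponential bound of Proposition~\ref{prop:capture} therefore forces $\hat X_n/\log n\to Z_1$, giving the first part of Theorem~\ref{thm:loc}.

We saw that $Z_1=Z_h$ exactly when $D_1>h$, so the limit in Theorem~\ref{thm:age} follows from Theorem~\ref{thm:flt}. The variable $D_1$ exceeds $1$, and has no finite atoms by Lemma~\ref{lem:traps}. It is finite, because $\ell\cdot Z_h\stackrel{d}{=}h\,\ell\cdot Z_1\to\infty$ in probability.
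\end{proof}

\section{High dimensions}\label{sec:tree}

\begin{proposition}[The conditions on the tree]
In high dimensions, almost-surely {\rm(H1)} and {\rm(H2)} hold, and {\rm(H3)}$_t$ holds for all $t>0$.
\end{proposition}
\begin{proof}
The tree $F$ consists of an infinite spine with compact trees attached, and given $F$, the height is a tree-indexed Brownian motion. It falls below $-a$ at some point of the spine, and this point separates $o$ from infinity. This gives (H1).

For two disjoint closed balls, the difference between the maxima of $V$ is the Gaussian increment along the connecting segment plus an independent term. It is therefore almost-surely non-zero. Traps are local maxima, so a countable family of balls shows that distinct traps have distinct heights. This gives (H2).

Let $y\neq y'$ be $t$-traps, and let $z$ be the point at which the segments $[o,y]$ and $[o,y']$ part. We claim that $w(z,y)\ne w(z,y')$. Otherwise both equal $w(y,y')$. By \eqref{eq:twotraps}, the minima of $V$ on $[z,y]$ and $[z,y']$ are then attained away from $y$ and $y'$, and $z$ is a branch point or the root. So the minima agree on two segments $[z,x]$ and $[z,x']$ from a countable family determined by $F$. This has probability zero, since $V-V(z)$ runs along them as two independent Brownian motions.

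We may thus suppose that $w(z,y)>w(z,y')=w(y,y')$. By \eqref{eq:twotraps},
\[ m_t(z)\ge\min\{w(z,y),V(y)-t\}>w(z,y'). \]
Every path from $o$ to $y'$ visits $z$, and afterwards a point of height $w(z,y')$. For small $\delta$, no such path is $(t,\delta)$-greedy. Since $K_{2t}$ contains finitely many pairs of $t$-traps, (H3)$_t$ follows.
\end{proof}

\section{The plane}\label{sec:plane}

We use the conventions of Section~\ref{subsec:arms}.

\begin{proposition}[The first two conditions]
In the plane, {\rm(H1)} and {\rm(H2)} hold almost-surely.
\end{proposition}
\begin{proof}
Condition (H1) follows from \eqref{eq:half} by transferring paths.

Let $y$ be a trap with $D(y)>2v$, and fix a small $\delta$. A partner of $y$ is joined to $\partial B(\varphi(y),v)$, and for large $r$ its cluster in this ball lies below height $V(y)+\delta$. The open arm is then flanked by two closed arms. So the lower half-annulus of radii $3\delta,v/2$ centred at distance $\delta$ above $\varphi(y)$ has three arms.

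Let $y'$ be a second trap of the same height, and take $v$ small. If $\varphi(y')\ne\varphi(y)$, then Lemma~\ref{lem:gen}(c) fails for every $\delta$ and all large $r$. If $\varphi(y')=\varphi(y)$ and $w(y,y')<V(y)-2v$, then the two open arms are disjoint, and Lemma~\ref{lem:gen}(b) fails. By Fatou's lemma, both cases have probability zero.
\end{proof}

\subsection{Basins and contacts}
By scaling, it is enough to prove (H3)$_t$ when $t$ is uniform on $[1,2]$ and independent of the percolation. We take $t$ to be so until the end of Section~\ref{subsec:avoid}, and include it in $\PP$ and $Q_\varepsilon$. Fix $M\ge10$, put $\Lambda:=B(0,M)$, and let $G_M$ be the event that $K_4^r\subseteq B(0,M/2)$.

Order the sites of the lattice by decreasing height, with ties broken from left to right, and let $z_1,z_2,\dots$ be the sites of $\Lambda$ in this order. An open cluster of $\{z_1,\dots,z_k\}$ is \emph{alive at step $k$} if it contains a site of height at least $V(z_k)+t$. Let $\AL_k$ be the union of these clusters, and write $\AL(a):=\AL_k$ for the last $k$ with $V(z_k)\ge a$. The sets $\AL_k$ increase with $k$, and
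\begin{equation}\label{eq:alive}
m_t\ge V(z_k)\quad\text{on }\AL_k.
\end{equation}

Each site is assigned to a \emph{basin} when it becomes alive. If $z_k$ is open and has a neighbour in $\AL_{k-1}$, then the newly alive sites in its cluster join the basin of the first such neighbour. Any other newly alive cluster starts a new basin, and we call its first site the \emph{summit} of the basin. We call $z_k$ a \emph{contact} if it is open and has neighbours in $\AL_{k-1}$ from two different basins. Two properties follow from the construction.
\begin{itemize}
\item[(B1)] An open path between different basins visits a contact. Indeed, if two adjacent sites lie in different basins, the one that became alive later is a contact.
\item[(B2)] Every alive site has an \emph{ancestral path}: an open path within its basin to the summit which, once in some $\AL_j$, stays there. This follows by induction on $k$.
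\end{itemize}
In particular, from the neighbours of a contact $z_k$ there are two disjoint open paths in $\AL_{k-1}$ that rise to height $V(z_k)+1$.

Let $\mathcal{Y}$ be the set of open sites $y$ whose cluster in $\Lambda\cap\{V\ge V(y)-\frac12\}$ has first site $y$ and diameter at least $\frac13$. This set does not depend on $t$, and it contains the summit of every basin involved in a contact. The clusters in its definition are disjoint, so the BK inequality gives, uniformly in $r$,
\begin{equation}\label{eq:Y}
Q_\varepsilon\big[|\mathcal{Y}|^2\big]\le C(M)\qquad\text{for }\varepsilon\le 1/20.
\end{equation}

\begin{lemma}[Contacts have no large dead ends]\label{lem:dead}
Fix $s\in(0,1)$. With $\PP$-probability tending to one as $r\to\infty$ and then $\delta\to0$, either $G_M$ fails or the following holds. For every contact $z\in K^r_3$, of height $a$, the open cluster $\Gamma$ of $z$ in $\{V\ge a-\delta\}\setminus\AL(a+\delta)$ has diameter less than $s$.
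\end{lemma}
\begin{proof}
Choose $\delta_2\ll s$, then $\delta_1\ll\delta_2$, then $\delta\ll\delta_1$. We may assume that Lemma~\ref{lem:gen}(b) holds with radii $5\delta_2,s/4$, that (a) holds with height $3\delta_1$ and diameter $\delta_2$, and that (c) holds with radii $\delta,\delta_1$.

For $y\in\mathcal{Y}$, let $D'(y)$ be the least loss of height along an open path in $\Lambda$ from $y$ to an earlier site. As $t$ is uniform, \eqref{eq:ac} and \eqref{eq:Y} allow us to assume that no $D'(y)$ lies in $[t,t+2\delta]$. Consider two basins meeting at $z$, and let $y$ be the later of their summits. Then $t\le D'(y)\le V(y)-a$, so $V(y)>a+t+2\delta$. Hence both summits lie in $A:=\AL(a+\delta)$. The two ancestral paths from the neighbours of $z$ thus enter $A$, at sites adjacent to $\Gamma$, and remain in $A$ from then on.

Suppose that $\Gamma$ has diameter at least $s$. Let $x\in A$ be any site adjacent to $\Gamma$, noting that $V(x)=a+\delta+O(1/r)$. Let $H$ be the open cluster of $x$ in the strip $\{a-\delta\le V\le a+2\delta_1\}$. By (a), $H$ has diameter less than $\delta_2$. Both $\Gamma$ and the cluster of $x$ in $A$ are larger, so $H$ contains a site of each at the top of the strip.

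These two sites are not connected in $\{V\ge a+\delta\}$. Add the sites of $H$ in order until they become connected. The last site added has height in $[a-\delta,a+\delta]$, and has two open arms to the top of the strip that are not connected through earlier sites of the strip. Its upper half-annulus of radii $\delta,\delta_1$ therefore has three arms. By (c), it follows that all the sites of $A$ adjacent to $\Gamma$ lie within distance $3\delta_2$ of one another.

Now consider the upper half-annulus of radii $5\delta_2,s/4$ centred at height $a-\delta$ below one of these sites. It is crossed by $\Gamma$, and by two disjoint paths in $A$. No open path inside it joins $\Gamma$ to $A$, so a closed crossing separates the arm in $\Gamma$ from an arm in $A$. This contradicts (b).
\end{proof}

\subsection{Greedy paths avoid contacts}\label{subsec:avoid}
The following is the key estimate of the paper.

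\begin{proposition}[Avoidance of contacts]\label{prop:key}
For every $M\ge10$,
\[ \lim_{\delta\to0}\limsup_{r\to\infty}\PP\big(G_M,\ \text{some $(t,\delta)$-greedy path from $0$ visits a contact}\big)=0. \]
\end{proposition}

The proof uses parameters $1\gg\varepsilon\gg u\gg s\gg\delta\gg1/r$, chosen in this order. Partition the plane into squares of side $s$, and keep those that meet $B(0,M/2)$ but not $B(0,3\varepsilon)$. Such a square $S$ is \emph{active} if it contains a contact. In that case, let $z_S=z_k$ be its first contact. We call the following sites \emph{explored} for $S$:
\begin{itemize}
\item the sites of $\Lambda$ of height at least $V(z_{k-1})+t$;
\item the sites of $\AL_{k-1}$, and their neighbours among $z_1,\dots,z_{k-1}$;
\item the site $z_S$.
\end{itemize}
The open explored sites are exactly those of $\AL_{k-1}\cup\{z_S\}$, and all sites later than $z_S$ are unexplored. Given $t$, the states of the explored sites determine $k$, the explored set, and the basins up to step $k-1$. Hence under $Q_\varepsilon$, conditionally on this information, the unexplored sites of $B(z_S,\varepsilon)$ are independent and open with probability $1/2$. We denote this conditional law by $Q^S$.

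The \emph{source} is the set of sites of $B(z_S,\varepsilon)$ of height at most $V(z_S)-u$. The \emph{target} is the set of sites of $B(z_S,3s)$ later than $z_S$. An \emph{approach} to $S$ is an open path of unexplored sites in $B(z_S,\varepsilon)$ from the source to the target. When we call an approach greedy, we mean $(t,\delta)$-greedy with floors computed inside $\Lambda$. This can only lower the floors, and \eqref{eq:alive} remains true.

\begin{lemma}[Few squares can be approached]\label{lem:count}
Uniformly in $s$ and in large $r$,
\[ \sum_SQ_\varepsilon(S\text{ is active and has an approach})\le C(M,u). \]
\end{lemma}
\begin{proof}
Call an active square \emph{sealed} if
\begin{itemize}
\item a closed path of unexplored sites in $B(z_S,\varepsilon)$ joins the source to the target, and
\item some circuit around $z_S$ in the annulus of radii $5s,6s$ has all its unexplored sites closed.
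\end{itemize}
Under $Q^S$, the first event is as likely as an approach, by symmetry. Both events are decreasing, and the second has probability at least $c$ by RSW. By FKG, it suffices to bound the expected number of sealed squares.

We claim that there cannot be three sealed squares, at mutual distances greater than $20s$, whose first contacts $x_1,x_2,x_3$ involve the same two basins and have heights within $u/2$ of one another. Given the claim, there are at most $C|\mathcal{Y}|^2M/u$ sealed squares, and \eqref{eq:Y} completes the proof.

Suppose that three such squares exist. For each $i$, choose a neighbour of $x_i$ in each of the two basins, as in the definition of a contact. Let $T$ be the union of the three ancestral paths in the first basin, and $T'$ the corresponding union in the second. These sets are connected and disjoint. Let $T''$ consist of the three closed paths, paths of sites later than $x_i$ in $B(x_i,4s)$ that join them to neighbours of the $x_i$, and all sites of height at most $\min_iV(x_i)-u/4$. Then $T''$ is connected, and is adjacent to each $x_i$ without containing any of them.

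We check that $T$ and $T'$ avoid $x_i=z_k$ and the later sites in $B(x_i,4s)$. The ancestral paths belonging to $x_i$ or to an earlier contact lie in $\AL_{k-1}$, so they do. An ancestral path belonging to a later contact starts outside the circuit around $x_i$. The open sites of that circuit all lie in $\AL_{k-1}$, so the path cannot cross it before entering $\AL_{k-1}$. By (B2), it then stays in $\AL_{k-1}$.

Thus $T,T',T'',\{x_1\},\{x_2\},\{x_3\}$ are disjoint connected sets, and each of the first three is adjacent to each of the last three. This is a $K_{3,3}$ minor of a planar graph, which is impossible.
\end{proof}

To show that an approach is unlikely to be greedy, we need other alive sites near the level of $z_S$, on many scales. Let $N$ be a large constant, and consider the scales
\[ \rho_j:=10s(4N)^j,\qquad 1\le j\le J, \]
where $J$ is maximal subject to $2N\rho_J\le u$. Note that $J\to\infty$ as $s\to0$. For an active square with $z_S=z_k$, let $H_j$ be the part above height $V(z_S)-\rho_j$ of the annulus around $z_S$ of radii $10\rho_j,N\rho_j$. Let $E_j$ be the event that an open path of unexplored sites in $H_j$ joins a neighbour of $\AL_{k-1}$ to the bottom of $H_j$. The scale $j$ is \emph{good} if $Q^S(E_j)\ge1/2$.

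\begin{lemma}[Many scales are good]\label{lem:good}
There are constants $N$ and $\theta>0$ such that, with $Q_\varepsilon$-probability tending to one as $r\to\infty$ and then $s\to0$, every active square has at least $\theta J$ good scales.
\end{lemma}
\begin{proof}
Two disjoint paths in $\AL_{k-1}$ cross $H_j$. If $E_j$ fails, they are joined in $H_j$ to neither of its two bottom sides, and so are flanked by two closed crossings. This gives four arms in the upper half-annulus of radii $13\rho_j,(N-3)\rho_j$ centred at distance $2\rho_j$ below the centre of $S$.

These deterministic half-annuli are disjoint, and the events $E_j$ are independent under $Q^S$. By \eqref{eq:arms}, the probability that $S$ is active and that $n$ given scales are all bad is therefore at most $2^n(CN^{-2-c})^n$. The probability that $S$ is active with fewer than $\theta J$ good scales is then at most
\[ 4^J\big(CN^{-2-c}\big)^{(1-\theta)J}\le(4N)^{-(2+c/2)J}\le C(u,N)\,s^{2+c/2}, \]
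provided that $\theta$ is small and $N$ is large. There are $O(s^{-2})$ squares.
\end{proof}

\begin{lemma}[Each good scale may force a fall]\label{lem:block}
There is a constant $c_0=c_0(N)>0$ such that, if $S$ is active and has $n$ good scales, then
\[ Q^S(S\text{ has a greedy approach})\le(1-c_0)^n\,Q^S(S\text{ has an approach}). \]
\end{lemma}
\begin{proof}
Represent sites by closed hexagons. Remove the explored hexagons from the interior of $B(z_S,\varepsilon)$, and let $\Omega$ be the component that contains the lower half of the ball (up to a layer of width $O(1/r)$). Each explored hexagon is joined to the outside of the ball by explored hexagons, so $\Omega$ is simply connected.

Fix a good scale $\rho$, and use coordinates $(x_1,x_2)$ centred at $z_S$ in units of $\rho$. Let $\lambda_a$ be the component of $\Omega\cap\partial B(0,a)$ that contains $(0,-a)$. These are nested crosscuts of $\Omega$ that separate the source from the target. Let $W(a,b)$ be the component of $\Omega\cap(B(0,b)\setminus B(0,a))$ that contains the lower half-annulus. It lies between $\lambda_a$ and $\lambda_b$. A \emph{barrier} in $W(a,b)$ is a lattice path in it that meets every lattice path in $\Omega$ from $\lambda_a$ to $\lambda_b$.

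Every circuit around the annulus of radii $a,b$ contains a barrier. Indeed, its intersection with $\Omega$ is a union of disjoint crosscuts that separates $\lambda_a$ from $\lambda_b$. As $\Omega$ is simply connected, one of these crosscuts does so on its own. It must meet the negative vertical axis, and so lies in $W(a,b)$. Applying RSW with auxiliary states at the remaining sites, we obtain the following fact.
\begin{itemize}
\item[$(*)$] If the sites of $W(a,a+1)$ outside a given set are independent and unbiased, then with probability at least $c(a)$ there is a barrier in $W(a,a+1)$ whose sites outside that set all have a prescribed state.
\end{itemize}

We now build a route that passes an alive site and then descends. Consider the rectangles
\begin{align*}
R_1&:=[-1,1]\times[-8,-\tfrac12], & R_2&:=[-1,8]\times[-8,-7],\\
R_3&:=[7,8]\times[-8,-\tfrac13], & R_4&:=[7,N+6]\times[-\tfrac23,-\tfrac13].
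\end{align*}
Let $\mathcal{O}$ be the set of sites joined to a neighbour of $\AL_{k-1}$ by an open path in $W(6,N+7)\cap\{x_2\ge-1\}$. By \eqref{eq:alive},
\begin{equation}\label{eq:O}
m_t\ge V(z_S)-\rho\quad\text{on }\mathcal{O}.
\end{equation}
Unexplored neighbours of $\AL_{k-1}$ are later than $z_S$, and so lie just below the horizontal axis. A path as in the event $E_j$ therefore crosses the band $\{-\frac23\le x_2\le-\frac13\}$, to the left or to the right of $z_S$. Reflecting the rectangles if necessary, we may suppose that it does so on the right with probability at least $1/4$. By FKG and RSW, $\mathcal{O}$ then contains a lengthwise crossing of $R_4$ with probability at least $c$.

Let $\mathcal{R}$ be the region between $\lambda_{1/2}$ and $\lambda_{2N}$, and condition on all the sites outside it. Let $I$ be the intersection of the following increasing events.
\begin{enumerate}[(i)]
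\item Open paths join the target to $\lambda_2$ on the inner side of $\lambda_2$, and the source to $\lambda_{N+4}$ on the outer side of $\lambda_{N+4}$.
\item There are open barriers in $W(1,2)$ and $W(N+4,N+5)$.
\item The rectangles $R_1,R_2,R_3$ have open lengthwise crossings.
\item The set $\mathcal{O}$ contains a lengthwise crossing of $R_4$.
\end{enumerate}
On $I$ these paths join up to give an approach. Conversely, any approach implies (i). By FKG, the conditional probability of $I$ is thus at least $c$ times that of an approach.

To decide whether $I$ occurs, it is enough to explore $\mathcal{O}$ with its closed boundary, and to reveal the sites outside $W(N+1,N+2)$ and $W(4,5)\setminus R_1$. The other sites remain independent and unbiased. By $(*)$, given $I$, the following event $I'$ has probability at least $c$:
\begin{itemize}
\item there is a barrier in $W(N+1,N+2)$ whose open sites all lie in $\mathcal{O}$, and a barrier in $W(4,5)$ whose open sites all lie in $R_1$.
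\end{itemize}
On $I'$, every approach visits $\mathcal{O}$, and later visits $R_1\cap W(4,5)$, where the height is at most $V(z_S)-4\rho$. Since $3\rho>\delta$, \eqref{eq:O} shows that no approach is greedy.

We have shown that, whatever the configuration outside $\mathcal{R}$, an approach is accompanied by $I'$ with conditional probability at least $c_0$. The event $I'$ depends only on the sites in $\mathcal{R}$, and these regions are disjoint for different scales. Applying the bound to the good scales one at a time proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
A contact has an open arm of length $1$ in the half-plane above it. By \eqref{eq:half}, we may therefore assume that there is no contact in $B(0,4\varepsilon)$. We may also assume that the conclusion of Lemma~\ref{lem:dead} holds with $(s,\delta)$ replaced by $(\varepsilon/2,2u)$, and by $(s,2\delta)$. With the parameters chosen in order, the total cost in probability is arbitrarily small.

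Suppose that a $(t,\delta)$-greedy path $\gamma$ from $0$ ends at a contact $z_j$, of height $a$, in the square $S$. The path lies in $K^r_3$, and all its sites have floor at most $a+\delta$. By \eqref{eq:alive}, it avoids $\AL(a+2\delta)$.

The first case of Lemma~\ref{lem:dead} shows that the final portion of $\gamma$ inside $B(z_j,\varepsilon/2)$ goes below height $a-2u$, and so visits the source of $S$. From its first visit to $\AL_j$ onwards, $\gamma$ stays above $a-\delta$, by \eqref{eq:alive}. The second case of the lemma shows that this part of $\gamma$ lies within distance $s$ of $z_j$. The site just before that first visit is open and adjacent to $\AL_j$ without belonging to it. It is thus later than $z_j$, and lies in the target. Open sites outside $\AL_j$ are unexplored for $S$, so $\gamma$ contains a greedy approach to $S$.

By Lemmas~\ref{lem:count}, \ref{lem:good} and \ref{lem:block}, the $Q_\varepsilon$-probability that some active square has a greedy approach is at most
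\[ C(M,u)(1-c_0)^{\theta J}+o(1). \]
This tends to zero as $r\to\infty$ and then $s\to0$, uniformly in $\delta<s$. By \eqref{eq:ac}, the same is true under $\PP$.
\end{proof}

\begin{proposition}[The third condition]
In the plane, for each $t>0$, {\rm(H3)}$_t$ holds almost-surely.
\end{proposition}
\begin{proof}
We continue to take $t$ uniform on $[1,2]$. By (H1), it suffices to work on the event that $\varphi(K_5)\subseteq B(0,M/3)$, on which $G_M$ holds for large $r$.

Let $y\in K_3$ be a $t$-trap, with partner $x$. Then $x$ becomes alive at a step $k$ with $V(z_k)\ge V(y)-t-o(1)$. The summit of its basin has height at least $V(z_k)+t$, and is joined to $x$ within $\{V\ge V(z_k)\}$. Since $D(y)>t$, this summit has height $V(y)+o(1)$. For large $r$, partners of $t$-traps of different heights therefore lie in different basins.

If (H3)$_t$ fails, then for every $\delta$ we can transfer two greedy paths to obtain, for all large $r$, $(t,2\delta)$-greedy paths from $0$ to two different basins. By (B1), one of them visits a contact. By Fatou's lemma and Proposition~\ref{prop:key}, this has probability zero.
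\end{proof}

\subsection{Localisation on the lattice scale}\label{subsec:lattice}

\begin{proof}[Proof of the planar parts of Theorems~\ref{thm:loc} and \ref{thm:age}]
Fix $t$, let $U$ and $b$ be as in Proposition~\ref{prop:capture}, and measure distances in lattice units. We first show that
\begin{equation}\label{eq:tail}
\sum_{x\in U:\,|x-b|>L}\frac{\pi(x)}{\pi(b)}\to0\quad\text{in probability, as $r\to\infty$ and then $L\to\infty$.}
\end{equation}
Since $Z_t\ne0$, we may assume that $6\varepsilon r\le|b|\le Mr/2$, with $\varepsilon$ small and $M$ large. Put $v:=\varepsilon r$. By \eqref{eq:top}, the terms with $|x-b|>v$ are negligible.

For $x\in U$ with $\rho:=|x-b|\le v$, both $b$ and $x$ are joined to $\partial B(b,4v)$, and their clusters in this ball contain no site higher than $b$. Let $k:=\ell\cdot(b-x)\ge0$. In the half-plane below $b$ there are then three arms in each of three disjoint half-annuli. The first is around $b$, with radii of order $1$ and $\rho$. The second is near $x$, with radii of order $1+k$ and $\rho$, and is omitted if $k$ is comparable to $\rho$. The third surrounds both, with radii of order $\rho$ and $v$. By \eqref{eq:arms}, for fixed $b$ and $x$ this has $Q_\varepsilon$-probability at most
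\[ \frac{C}{\rho^2}\cdot\frac{(1+k)^2}{\rho^2}\cdot\frac{\rho^2}{v^2}. \]
We multiply by $\pi(x)/\pi(b)\le Ce^{-k}$, and sum over the $O(r^2)$ choices of $b$ and over $x$ with $\rho>L$. The result is at most $C(\varepsilon,M)/L$, and \eqref{eq:tail} follows from \eqref{eq:ac}.

By \eqref{eq:capture} and \eqref{eq:tail}, $X_{\floor{e^{rt}}}-b$ is tight. The largest atom of the quenched law is consequently bounded below in probability, and \eqref{eq:tail} shows that its distance from $b$ is tight as well. This proves Theorem~\ref{thm:loc}.

For Theorem~\ref{thm:age}, take $r=\log n$. If $D_1>h$, then \eqref{eq:top} shows that the vertices $b$ for $t=1$ and for $t=h$ coincide for large $r$. If $D_1<h$, they are at a distance of order $r$.
\end{proof}

\appendix
\section{Convergence of the incipient infinite cluster}\label{sec:app}

Here we prove Proposition~\ref{prop:conv}. Distances are in lattice units.

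\subsection{The plane}
Let $\alpha_n$ be the probability of an open arm from $0$ to distance $n$. We use the following part of \cite[Theorem 1.1]{DMMY}. Consider the cluster $\mathcal{X}_n$ of largest diameter in an $n\times n$ rhombus, with the metric $d_n$, the map $x\mapsto x/n$, and the counting measure divided by $n^2\alpha_n$. It converges in distribution to a $\mathrm{CLE}_6$ gasket with its canonical measure, in the Gromov-Hausdorff-Prokhorov topology for spaces with maps. By symmetry we may condition $\mathcal{X}_n$ to be open. The convergence persists if it is rooted at a uniformly chosen vertex $x$.

We claim that the configuration in $B(x,\varepsilon n)$, seen from $x$, is within total variation distance $o(1)$ of $\PP$ as $n\to\infty$ and then $\varepsilon\to0$. This is a mesoscopic form of J\'arai's theorem \cite{Ja}. With probability close to one, $\mathcal{X}_n$ has diameter at least $cn$ and size at least $cn^2\alpha_n$. First moment bounds then show that, with probability $1-o(1)$:
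\begin{itemize}
\item $B(x,\varepsilon^{1/2}n)$ lies in the rhombus;
\item an open circuit surrounds $x$ in the annulus of radii $\varepsilon^{3/4}n,\varepsilon^{1/2}n$, since by FKG an arm only makes this more likely;
\item $B(x,\varepsilon^{1/2}n)$ contains a fraction $o(1)$ of $\mathcal{X}_n$, since given an arm from $x$ the expected number of sites of this ball in the cluster of $x$ is $O(\varepsilon n^2\alpha_{\varepsilon^{1/2}n})$.
\end{itemize}
Condition on $x$, on the outermost such circuit $\Gamma$, and on the sites outside it. The interior of $\Gamma$ does not affect which cluster has the largest diameter, and it changes the weight $1/|\mathcal{X}_n|$ of the root by a factor $1+o(1)$. So the law of the interior is within $o(1)$ of $P(\,\cdot\mid x\leftrightarrow\Gamma)$.

The claim now follows from the standard one-arm coupling (see \cite{Ke,GPS}). Sample two laws conditioned on an arm, together with $P$, monotonically and from the outside inwards, until the $P$-configuration shows an open circuit. This circuit is open in all three configurations, and inside it the two conditioned laws agree. By RSW, it is found outside $B(x,\varepsilon n)$ with probability at least $1-C\varepsilon^c$.

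The ball of radius $L$ in $\CC_r$ is determined by the configuration within distance $3Lr$ of the origin. Taking $n=\floor{4Lr/\varepsilon}$, we see that the laws of $\CC_r$ are Cauchy as $r\to\infty$. The maps $\varphi_r$ are uniformly Lipschitz, so by completeness the laws converge, to that of a space $F$ with compact closed balls. Scale invariance follows by comparing $r$ with $ar$. The space $F$ is unbounded, and any $x,y\in F$ lie in a compact connected set of diameter $d_F(x,y)$, since both properties pass to the limit. So $F$ is complete and locally connected, and $x,y$ are joined by a path in any neighbourhood of that set.

\subsection{High dimensions}
Write $E_p$ for expectation under percolation with parameter $p$, $\CC_0$ for the cluster of the origin, and $B_R$ for its ball of graph radius $R$. Let $\mathbb{N}$ be the excursion measure of Brownian trees with Brownian embedding, and $\mu$ the mass measure. We use \cite[Theorems 1.6 and 6.1]{BH} (see also the summary in \cite[Sections 1 and 2]{CCF}). For $\lambda>0$, the probability that $|\CC_0|\ge\lambda C_1r^4$ is asymptotic to $C_2r^{-2}\lambda^{-1/2}$. Conditionally on this event, $\CC_0$ with the metric $d_r$, the map $\varphi_r$ and the counting measure divided by $C_1r^4$ converges to $\mathbb{N}(\,\cdot\mid\text{mass}\ge\lambda)$, in the rooted Gromov-Hausdorff-Prokhorov topology for spaces with maps.

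We equip $\CC_r$ with the same rescaled measure, and write $\mathbf{K}$ for the law of the self-similar continuum random tree with its mass measure and Brownian embedding. We show that subsequential limits have a bounded density with respect to $\mathbf{K}$, and then that this density is constant.

\emph{Domination.} By \cite{HJ}, $\PP$ is the local limit as $p\uparrow p_c$ of the size-biased laws $E_p[|\CC_0|\,\cdot\,]/E_p|\CC_0|$. Given the cluster up to graph distance $j$, the mean of $|\CC_0|$ is at most $|B_j|+|B_j\setminus B_{j-1}|\,E_p|\CC_0|$. Letting $p\uparrow p_c$ and averaging over $R<j\le2R$, we obtain
\begin{equation}\label{eq:dom}
\PP[g]\le R^{-1}E_{p_c}\big[g\,|B_{2R}\setminus B_R|\big]
\end{equation}
for every function $g\ge0$ of $B_R$.

Let $R$ correspond to the radius $L$ in $d_r$. Clusters smaller than $\lambda r^4$ contribute $O(\lambda^{1/2})$ to the total mass on the right of \eqref{eq:dom}. The BK inequality and \cite{KN} give $E_{p_c}|B_{2R}|^2\le(E_{p_c}|B_{2R}|)^3\le CR^3$, which provides uniform integrability. The measures on the right of \eqref{eq:dom} thus converge to a constant multiple of
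\[ L^{-1}\,\mathbb{N}\big[\;\cdot\;\mu(\{L<d(o,\cdot)\le2L\})\big]. \]
By Bismut's spinal decomposition (see \cite{DLG}), on functions of the ball of radius $L$ this is a multiple of $\mathbf{K}$ that does not depend on $L$. Hence the laws of $\CC_r$ are tight, and any subsequential limit $\nu$ has a bounded density $h$ with respect to $\mathbf{K}$.

\emph{Re-rooting.} Put $\psi(x,y):=(1-d(x,y)/L)_+$ and $\Psi(x):=\int\psi(x,y)\mu(dy)$. Consider the Markov step $T\mapsto T'$ that moves the root to $y$ with the sub-probability law
\[ \frac{\psi(o,y)}{\Psi(o)+\Psi(y)}\,\mu(dy), \]
re-centring the embedding, and otherwise does nothing. The size-biased percolation laws are invariant under uniform re-rooting, so they are reversible for this step. This property passes to the limits $\PP$ and $\nu$. In the same way it holds for $\mathbf{K}$, which is the local limit of $\mathbb{N}$ conditioned on large mass. Since both $\mathbf{K}$ and $h\mathbf{K}$ are reversible, $h(T)=h(T')$ almost-surely under $\mathbf{K}$.

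Given $\varepsilon>0$, choose a bounded function $h_0$ of the ball of some radius $a$ with $\mathbf{K}|h-h_0|\le\varepsilon$. Then $h_0(T)$ and $h_0(T')$ differ by at most $2\varepsilon$ in mean, for every $L$. Let $T_1,T_2$ have law $\mathbf{K}$, be independent along the first $a$ units of the spine and the trees attached there, and agree beyond that up to translation. Then $h_0(T_1)$ and $h_0(T_2)$ are independent.

By scaling, the root moves with a probability $q>0$ that does not depend on $L$, and it then moves a distance of order $L$. The parts on which $T_1$ and $T_2$ differ are compact, so their effect on the step vanishes as $L\to\infty$. We can therefore couple the two steps so that, on an event of probability $q-o(1)$ that is asymptotically independent of these parts, both roots move to the same distant point. On this event $h_0(T_1')=h_0(T_2')$. It follows that $h_0(T_1)$ and $h_0(T_2)$ differ by at most $4\varepsilon/q$ in mean. As $\varepsilon$ is arbitrary, $h$ is constant and $\nu=\mathbf{K}$. The other assertions of Proposition~\ref{prop:conv} are standard properties of this tree.

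\end{document}
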